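\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Bb}{\mathfrak B}
\newcommand{\db}{\overline\partial}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Homogeneous relations among Toeplitz operators]
{Homogeneous relations among Toeplitz operators on Bergman spaces in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using symbols with sparse moment matrices and differential operators of infinite order, we prove a universality theorem for Toeplitz operators on the Bergman space of the unit ball, or of any bounded domain, in $\C^n$ with $n\geqslant2$. There is an injective compact self-adjoint operator $B$ such that a single unitary operator turns $A\otimes B$ into a Toeplitz operator with smooth compactly supported symbol, simultaneously for all rapidly decreasing matrices $A$. Hence Toeplitz operators reproduce exactly the homogeneous relations satisfied by any finite family of matrices and their adjoints. In particular, there are nilpotent Toeplitz operators of every order.
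\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded domain in $\C^n$, the main example being the unit ball $\mathbb B_n$, and let $dV$ be Lebesgue measure. The Bergman space $L_a^2(\Omega)$ is the closed subspace of holomorphic functions in $L^2(\Omega,dV)$. For $f\in L^\infty(\Omega)$, the \emph{Toeplitz operator} $T_f$ is determined by
\[
\ip{T_fh}{g}=\int_\Omega f\,h\,\overline g\,dV,\qquad h,g\in L_a^2(\Omega).
\]
The best known algebraic question about these operators is the \emph{zero-product problem}.

\begin{question}\label{q:zero}
Does $T_{f_1}T_{f_2}\cdots T_{f_m}=0$ force one of the bounded symbols $f_j$ to vanish almost everywhere?
\end{question}

Zero products, nilpotence, commutativity and normality are all expressed by homogeneous polynomials in the operators and their adjoints. We study all such relations at once.

\begin{question}\label{q:general}
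Which systems of homogeneous relations can hold among nonzero Toeplitz operators and their adjoints?
\end{question}

On the Hardy space of the disk, Question \ref{q:zero} has an affirmative answer. This is due to Brown and Halmos \cite{BH} for two factors and to Aleman and Vukoti\'c \cite{AV} in general.

On the Bergman space of the disk, Ahern and \v Cu\v ckovi\'c \cite{AC} obtained the same answer for two bounded harmonic symbols. Luecking \cite{Lu} showed that a nonzero Toeplitz operator with bounded symbol has infinite rank, and Choe \cite{Ch} and Rozenblum and Shirokov \cite{RS} extended this to several variables. These results raised the question whether products of nonzero Toeplitz operators also have infinite rank; see \cite{Ro}. Le \cite{Le1,Le2} proved that they do, on the ball and on the disk, if all symbols but one are radial. Qin, Liu and Huang \cite{QLH} treated two factors on the disk when one symbol has a finite angular Fourier expansion.

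For harmonic symbols on the ball, Choe and Koo \cite{CK} answered Question \ref{q:zero} affirmatively under restrictions on the boundary regularity and on the number of factors. Recently, Wang and Zhao \cite{WZ} did so for any number of harmonic symbols that are continuous on the closed ball. Their paper is the starting point of this work.

The closest earlier results in the opposite direction concern the Fock space. There Bauer and Le \cite{BL} found a zero product of three Toeplitz operators with nonzero bounded radial symbols, and Qin \cite{Qin} found one with two Schwartz symbols when $n\geqslant2$. These examples rest on explicit Gaussian identities. The Bergman space problem is listed as open in \cite{Qin,WZ}.

We show that, for $n\geqslant2$, Toeplitz operators can satisfy any homogeneous relations that matrices can. Write $\ell^2=\ell^2(\{1,2,\dots\})$, and let $\mathcal S$ be the $*$-algebra of operators on $\ell^2$ whose matrices satisfy
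\[
\sup_{a,b\geqslant1}|A_{ab}|\,e^{a^5+b^5}<\infty .
\]
It contains every finite matrix, extended by zero. Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
Let $n\geqslant2$. There is an injective compact self-adjoint operator $B$ on $\ell^2$, with $\|B\|=1$, that has the following property. Let $\Omega\subset\C^n$ be a bounded domain, let $U\subset\Omega$ be nonempty and open, and let $Z$ be an invertible operator on $\ell^2\otimes\ell^2$. Then there are a unitary operator $W:\ell^2\otimes\ell^2\to L_a^2(\Omega)$ and a linear map $\sigma:\mathcal S\to C_c^\infty(U)$ such that $\sigma(A^*)=\overline{\sigma(A)}$ and
\[
T_{\sigma(A)}=WZ(A\otimes B)Z^*W^*,\qquad A\in\mathcal S .
\]
In particular, $Z=I$ gives $T_{\sigma(A)}=W(A\otimes B)W^*$.
\end{theorem}

In the next statement, $s_j(R)$ is the $j$-th singular value of $R$.

\begin{corollary}\label{cor:main}
Let $n$, $\Omega$ and $U$ be as in Theorem \ref{thm:main}.
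\begin{enumerate}
\item[\emph{(a)}] Let $R_1,\dots,R_k$ be square matrices of the same size or, more generally, compact operators on a separable Hilbert space with $s_j(R_i)=O(e^{-j^6})$. There are $f_1,\dots,f_k\in C_c^\infty(U)$ such that
\[
\|p(T_{f_1},\dots,T_{f_k},T_{f_1}^*,\dots,T_{f_k}^*)\|
=\|p(R_1,\dots,R_k,R_1^*,\dots,R_k^*)\|
\]
for every homogeneous noncommutative polynomial $p$ of positive degree.
\item[\emph{(b)}] For each $m\geqslant2$, some $f\in C_c^\infty(U)$ satisfies $T_f^m=0$ and $T_f^{m-1}\neq0$. There is also an infinite-dimensional subspace of $C_c^\infty(U)$ in which $T_fT_g=0$ for all $f$ and $g$.
\item[\emph{(c)}] For each $k\geqslant1$, there are a linear map $\omega:M_k(\C)\to C_c^\infty(U)$ and a rank-preserving homomorphism $\pi$ from $M_k(\C)$ into the operators on $L_a^2(\Omega)$ such that $T_{\omega(A)}T_{\omega(A')}=\pi(AA')$ for all $A,A'$. For example, the square of a Toeplitz operator can be an idempotent of rank one.
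\end{enumerate}
\end{corollary}

Thus, for $n\geqslant2$, Question \ref{q:zero} has a negative answer even when all the factors are equal. By the finite rank theorem of \cite{Ch,RS}, the factor $B$ cannot be removed from Theorem \ref{thm:main}. We also point out what is not proved here: our method does not apply to $n=1$, and it does not decide Question \ref{q:zero} for discontinuous harmonic symbols.

Let us explain the idea. If $D$ and $D'$ are holomorphic differential operators and $\varphi$ is a test function, then integration by parts shows that $\int\varphi\,Dh\,\overline{D'g}\,dV$ is the form of a Toeplitz operator. A differential operator of order about $j^{1/n}$ can extract any of the first $j$ Taylor coefficients of $h$ with small error. We want to send such coefficients to the vectors $y_j$ of an orthonormal basis for the orthogonal complement of the kernel of the form $\int\varphi\,h\,\overline g\,dV$. The derivatives cost a factor $\exp(Cj^{1/n}\log j)$. For a typical $\varphi$, the size of $y_j$ on the support is about $\exp(-cj^{1/n})$, which is not small enough. So we first construct a $\varphi$ whose form has a very large kernel. The proof has three parts.

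\begin{enumerate}
\item[(i)] Section \ref{sec:sparse} produces a smooth $\varphi$ whose form has rank $O(K^{n-1/2})$, instead of $K^n$, on the polynomials of degree less than $K$ in each variable. In one variable we obtain small rank only on long ranges of $K$. A second variable covers the remaining ranges, and this is where $n\geqslant2$ is needed.
\item[(ii)] Section \ref{sec:diff} applies differential operators of infinite order to $\varphi$. It shows that every triangular operator has a small Hilbert--Schmidt perturbation $\widetilde X$ for which all the operators $\widetilde X(A\otimes B)\widetilde X^*$ are Toeplitz operators.
\item[(iii)] In Section \ref{sec:proof}, the contraction principle makes $\widetilde X$ equal to $Z$ up to a unitary factor.
\end{enumerate}

Two familiar devices are used. Oscillating factors $e^{\Psi-\overline\Psi}$ with $\Psi$ holomorphic occur, for a different purpose, in Bukhgeim's work on inverse problems \cite{Bu}. Operators of infinite order acting on Gevrey functions belong to the theory of ultradistributions \cite{Ko}.

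\section{Preliminaries}

We write $\Delta_r=\{z\in\C^n:\max_i|z_i|<r\}$, and $\partial,\db$ for the Wirtinger derivatives. The positive constants $C$ and $c$ may change from line to line. We need Luecking's theorem \cite{Lu} in the following form: if $\varphi\in C_c(\C)$ is not identically zero, then the matrix $\bigl(\int\varphi\,z^j\overline z^k\,dV\bigr)_{j,k\geqslant0}$ has infinite rank.

\subsection{Gevrey estimates in one variable}\mbox{}

Let $M>0$ and $L\geqslant1$. For a function $u$ smooth near $S\subset\C$, we say that $u\in\G(M,L)$ on $S$ if
\[
|\partial^j\db^{\,k}u(z)|\leqslant M L^{j+k}\,(j+k)!^2,\qquad z\in S,\quad j,k\geqslant0 .
\]
When $S$ is not specified, $S=\C$.

\begin{lemma}\label{lem:gevrey}
The following hold on any set $S$.
\begin{enumerate}
\item[\emph{(a)}] $\G(M,L)\cdot\G(M',L')\subset\G(MM',L+L')$.
\item[\emph{(b)}] A derivative of order $m$ maps $\G(M,L)$ into $\G(M(4L)^m m!^2,4L)$.
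\item[\emph{(c)}] A holomorphic or antiholomorphic function that is bounded by $M$ within distance $1/L$ of $S$ belongs to $\G(M,L)$.
\item[\emph{(d)}] Let $u\in\G(M,L)$ and $v\in\G(M',L)$, and put $\mathcal Lu=\partial(vu)$. Then $|\mathcal L^mu|\leqslant(m+1)M(M'Lm^3)^m$ for $m\geqslant1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a), (b) and (c) follow from the Leibniz rule, the inequality $(i+m)!\leqslant2^{i+m}i!\,m!$ and Cauchy's estimates, respectively. For (d), expand $\mathcal L^mu$ into $(m+1)!$ terms. Each is a product of one derivative of $u$ and $m$ derivatives of $v$, of total order $m$, and so is at most $M(M'L)^m m!^2$.
\end{proof}

For $0<\delta\leqslant1$, there is a \emph{cutoff between $r$ and $r+\delta$}: a function in $\G(C,C/\delta)$ that equals $1$ for $|z|\leqslant r$ and $0$ for $|z|\geqslant r+\delta$. To obtain it, convolve the characteristic function of a disk with a rescaled bump function of Gevrey order two.

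\begin{lemma}\label{lem:fourier}
Let $\psi\in\G(M,L)$ be supported in the unit disk, and let $d\geqslant1$. There are numbers $c_\tau$, $\tau\in\frac12\mathbb Z[\mathrm i]$, with $|c_\tau|\leqslant M$ such that, on the unit disk,
\[
\psi-\sum_{|\tau|\leqslant d}c_\tau e^{\tau z-\overline{\tau z}}
\in\G\bigl(CML^2e^{-\frac18\sqrt{d/L}},\,64L\bigr).
\]
\end{lemma}

\begin{proof}
Let $c_\tau$ be the Fourier coefficients of $\psi$ on $[-\pi,\pi]^2$, and put $x=\sqrt{|\tau|/L}$. The bound for $\partial^m\psi$ gives $|\tau|^m|c_\tau|\leqslant ML^m m!^2$. Taking $m=0$ and $m=\lfloor x/e\rfloor$, we get $|c_\tau|\leqslant M$ and $|c_\tau|\leqslant e^2Me^{-x/2}$. Moreover, $|\tau|^l=L^lx^{2l}\leqslant(64L)^l\,l!^2e^{x/4}$ for all $l\geqslant0$. It remains to observe that $\sum_{|\tau|>d}e^{-x/4}\leqslant CL^2e^{-\frac18\sqrt{d/L}}$.
\end{proof}

\subsection{Taylor polynomials and differential operators}\mbox{}

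For $h$ holomorphic near $z\in\C^n$, let
\[
(J_z^qh)(w)=\sum_{|\alpha|<q}\frac{\partial^\alpha h(z)}{\alpha!}(w-z)^\alpha .
\]
If $h$ is holomorphic on $\Delta_5$, then Cauchy's estimates for $t\mapsto h(z+t(w-z))$ on $|t|\leqslant2$ give
\begin{equation}\label{eq:taylor}
|(J_z^qh)(w)-h(w)|\leqslant2^{1-q}\sup_{\Delta_5}|h|,\qquad z,w\in\Delta_1 .
\end{equation}
A linear functional $\lambda$ on the polynomials of degree less than $q$ defines a differential operator
\begin{equation}\label{eq:D}
Dh(z)=\lambda(J_z^qh)=\sum_{|\alpha|<q}c_\alpha(z)\partial^\alpha h(z),
\qquad c_\alpha(z)=\frac{\lambda\bigl((\,\cdot-z)^\alpha\bigr)}{\alpha!}.
\end{equation}
Each $c_\alpha$ is a holomorphic polynomial of degree at most $|\alpha|$. Set
\[
D^tu=\sum_\alpha(-\partial)^\alpha(c_\alpha u),\qquad
\overline D^{\,t}u=\sum_\alpha(-\db)^\alpha(\overline{c_\alpha}\,u).
\]
For two such operators $D_1$ and $D_2$, the maps $D_1^t$ and $\overline D_2^{\,t}$ commute, and
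\begin{equation}\label{eq:parts}
\int\bigl(D_1^t\overline D_2^{\,t}u\bigr)\,h\,\overline g\,dV=\int u\,D_1h\,\overline{D_2g}\,dV
\end{equation}
whenever $u\in C_c^\infty$ and $h,g$ are holomorphic near its support.

\section{Symbols with sparse moment matrices}\label{sec:sparse}

We first work in one variable, and pass to $\C^n$ at the end of the section. Let $\Pp_K$ be the space of polynomials of degree less than $K$, with the inner product for which the monomials are orthonormal. We say that $\varphi$ \emph{annihilates} $\Nn\subset\C[z]$ if $\int\varphi\,h\,\overline g\,dV=0$ for all $h\in\Nn$ and all $g\in\C[z]$.

Let $\frac12\leqslant r\leqslant\frac34$. A pair $(\varphi,\Nn)$ is called \emph{$(K,r)$-admissible} if $\varphi\in\G(e^K,K^{20})$ is real-valued and supported in $\{|z|\leqslant r\}$, $\Nn$ is a subspace of $\Pp_K$, and
\begin{equation}\label{eq:admissible}
\Bigl|\int\varphi\,h\,\overline z^k\,dV\Bigr|\leqslant e^{-K^3}r^k\|h\|,\qquad h\in\Nn,\quad k\geqslant0 .
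\end{equation}
Fix $\Gamma=132^2$. The next lemma makes this approximate kernel exact and creates a much larger approximate kernel.

\begin{lemma}\label{lem:step}
Let $K$ be an integer exceeding a suitable absolute constant, and put $N=K^\Gamma$. Suppose that $(\varphi,\Nn)$ is $(K,r)$-admissible and $\widetilde r=r+6/K\leqslant\frac34$. Then there is an $(N,\widetilde r)$-admissible pair $(\widetilde\varphi,\widetilde\Nn)$ such that
\begin{enumerate}
\item[\emph{(a)}] $\widetilde\varphi-\varphi\in\G(e^{-K},N^{20})$;
\item[\emph{(b)}] $\widetilde\varphi$ annihilates $\Nn$;
\item[\emph{(c)}] $\Nn\subset\widetilde\Nn$, and $\widetilde\Nn$ has codimension at most $K^{66}$ in $\Pp_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants in this proof are absolute, and all estimates are asserted for large $K$. We use Lemma \ref{lem:gevrey}(a)--(c) without further mention. There are four steps.

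\textbf{Step 1. Writing $\varphi$ in terms of operators that vanish on $\Nn$.}

Choose an orthonormal basis $p_1,\dots,p_K$ of $\Pp_K$ that contains a basis of $\Nn$. Put $i_a=1$ if $p_a\in\Nn$, and $i_a=0$ otherwise. Define
\[
D_ah(z)=\ip{J_z^Kh}{p_a}=\sum_{j<K}c_{aj}(z)h^{(j)}(z),\qquad M_a=\partial^{\,i_a}D_a .
\]
If $h\in\Pp_K$, then $D_ah$ is the constant $\ip h{p_a}$. Therefore
\begin{equation}\label{eq:kill}
M_ah=0,\qquad h\in\Nn,\quad1\leqslant a\leqslant K .
\end{equation}
We have $\sum_ap_ac_{aj}=\delta_{j0}$, so $\sum_aD_a^t(p_au)=u$ for all smooth $u$. With $\varphi_{ab}=\varphi\,p_a\overline{p_b}$, this gives
\begin{equation}\label{eq:rep}
\varphi=\sum_{a,b}D_a^t\overline D_b^{\,t}\varphi_{ab}.
\end{equation}
Also $|c_{aj}(z)|\leqslant(1+|z|)^j/j!$. Hence, on functions supported in the unit disk,
\begin{equation}\label{eq:loss}
D_a^t\overline D_b^{\,t}:\G(M,L)\longrightarrow\G(Me^{K^2},12L),\qquad L\leqslant N^{19}.
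\end{equation}

Since $|p_a|\leqslant K$ on the unit disk, $\varphi_{ab}\in\G(K^2e^K,2K^{20})$. Let
\[
G_{ab}=\pi^{-1}\log|z|^2*\varphi_{ab},\qquad
E_{ab}=\partial^{\,1-i_a}\db^{\,1-i_b}G_{ab}.
\]
Then $\partial^{\,i_a}\db^{\,i_b}E_{ab}=\varphi_{ab}$. For $|z|>r$,
\[
\pi G_{ab}(z)=\mu_0^+\log|z|^2-\sum_{k\geqslant1}\frac{\mu_k^+z^{-k}+\mu_k^-\overline z^{-k}}{k},
\]
where $\mu_k^+=\int\varphi_{ab}\,z^k\,dV$ and $\mu_k^-=\int\varphi_{ab}\,\overline z^k\,dV$. If $i_a=1$, then \eqref{eq:admissible} gives $|\mu_k^-|\leqslant Ke^{-K^3}r^k$ for all $k\geqslant0$. If $i_b=1$, the same bound holds for $\mu_k^+$, because $\varphi$ is real. In each of the four cases, the differentiations defining $E_{ab}$ remove every moment for which we have no such bound. Consequently,
\[
E_{ab}\in\G(K^Ce^{-K^3},CK)\quad\text{on }\ r+1/K\leqslant|z|\leqslant r+2/K .
\]
Let $\chi$ be a cutoff between these two radii, and set $\psi_{ab}=\chi E_{ab}$. Then
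\begin{equation}\label{eq:psi}
\psi_{ab}\in\G(e^{2K},K^{21}),\qquad
\partial^{\,i_a}\db^{\,i_b}\psi_{ab}-\varphi_{ab}\in\G(e^{-K^3/2},K^2).
\end{equation}

\textbf{Step 2. Inserting an oscillating factor.}

Put
\[
d=K^{30},\quad s=K^4,\quad r_1=r+3/K,\quad r_2=r_1N^{12/s},\quad\Theta(z)=(z/r_1)^s,
\]
and note that $r_2+2/s\leqslant r+5/K$. Lemma \ref{lem:fourier} gives sums
\[
Q_{ab}=\sum_{|\tau|\leqslant d}c_{ab\tau}e^{\tau z-\overline{\tau z}},\qquad|c_{ab\tau}|\leqslant e^{2K},
\]
with $Q_{ab}-\psi_{ab}\in\G(e^{-K^4},K^{22})$ on the unit disk. Let $\widetilde\chi$ be a cutoff between $r_2$ and $r_2+1/s$, and define
\[
\widetilde\psi_{ab}=\widetilde\chi\,Q_{ab}\,e^{\Theta-\overline\Theta},\qquad
\widetilde\varphi=\operatorname{Re}\sum_{a,b}D_a^t\overline D_b^{\,t}\,\partial^{\,i_a}\db^{\,i_b}\widetilde\psi_{ab}.
\]

For $|z|\leqslant r+5/(2K)$, we have $|\Theta|\leqslant e^{-K^3/2}$. Hence $e^{\Theta-\overline\Theta}-1\in\G(Ce^{-K^3/2},CK)$ on the support of $\psi_{ab}$. For $|z|\leqslant r_2+2/s$, we have $|\Theta'|\leqslant N^{13}$. Thus $|\Theta-\Theta(z_0)|\leqslant1$ within distance $N^{-13}$ of any point $z_0$ in the support of $\widetilde\chi$. As $e^{\Theta-\overline\Theta}$ has modulus one at $z_0$, it belongs to $\G(C,CN^{13})$ on that support. It follows that
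\[
\widetilde\psi_{ab}-\psi_{ab}
=\widetilde\chi\,(Q_{ab}-\psi_{ab})e^{\Theta-\overline\Theta}+\psi_{ab}(e^{\Theta-\overline\Theta}-1)
\in\G(e^{-K^3/3},N^{14}).
\]
Together with \eqref{eq:psi}, this yields
\[
\partial^{\,i_a}\db^{\,i_b}\widetilde\psi_{ab}-\varphi_{ab}\in\G(e^{-K^3/4},N^{15}).
\]
Now \eqref{eq:rep} and \eqref{eq:loss} prove (a). In particular, $\widetilde\varphi\in\G(e^N,N^{20})$. This function is real and supported in $\{|z|\leqslant\widetilde r\}$.

\textbf{Step 3. Defining the new subspace.}

Let $\mathcal F$ be the set of polynomials $\pm(\Theta+\tau z)$ with $\tau\in\frac12\mathbb Z[\mathrm i]$ and $|\tau|\leqslant d$. It has at most $50d^2$ elements. By \eqref{eq:parts}, the form $\int\widetilde\varphi\,h\,\overline g\,dV$ is a linear combination, with coefficients of modulus at most $e^{2K}$, of the forms
\begin{equation}\label{eq:forms}
\int\widetilde\chi\,e^{\Psi-\overline\Psi}\,M_ah\,\overline{M_bg}\,dV,
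\qquad\Psi\in\mathcal F,\quad1\leqslant a,b\leqslant K .
\end{equation}
So (b) follows from \eqref{eq:kill}. Define
\[
\widetilde\Nn=\bigl\{h\in\Pp_N:\ M_ah\in(\partial+\Psi')\,\C[z]\ \text{ for all }a\text{ and all }\Psi\in\mathcal F\bigr\}.
\]
This space contains $\Nn$. The operator $\partial+\Psi'$ raises degrees by exactly $s-1$, so its range has codimension $s-1$ in $\C[z]$. The codimension of $\widetilde\Nn$ is therefore at most $50d^2Ks\leqslant K^{66}$, which proves (c).

\textbf{Step 4. Estimating the moments on the new subspace.}

Let $h\in\widetilde\Nn$ with $\|h\|=1$, and let $g=z^k$. Fix one of the forms \eqref{eq:forms}, and write $M_ah=q'+\Psi'q$ with $q\in\C[z]$. Both $M_ah$ and $q$ have degree less than $N$. Since $|h|\leqslant4^N$ on $|z|\leqslant4$, Cauchy's estimates give $|M_ah|\leqslant e^{2N}$ on $|z|\leqslant2$. On the circle $|z|=2$, we have $|\Psi'|\geqslant2^{s-1}-d\geqslant N+1$, while Bernstein's inequality gives $\max|q'|\leqslant N\max|q|$. Hence $|q|\leqslant e^{2N}$ on $|z|\leqslant2$.

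The function $u=q\,\partial\widetilde\chi$ thus belongs to $\G(e^{3N},N)$, and it is supported in the annulus $r_2\leqslant|z|\leqslant r_2+1/s$. Within distance $1/s$ of this annulus,
\[
|\Psi'|\geqslant e^{-3}sN^{12}-d\geqslant N^{12}.
\]
So $v=1/\Psi'$ belongs to $\G(N^{-12},N)$ on the annulus. We now use
\[
e^{\Psi-\overline\Psi}M_ah=\partial\bigl(q\,e^{\Psi-\overline\Psi}\bigr),\qquad
e^{\Psi-\overline\Psi}=v\,\partial e^{\Psi-\overline\Psi},\qquad
\partial\,\overline{M_bg}=0 .
\]
After $m+1$ integrations by parts, the integral \eqref{eq:forms} becomes
\[
\pm\int(\mathcal L^mu)\,e^{\Psi-\overline\Psi}\,\overline{M_bg}\,dV,
\]
with $\mathcal L$ as in Lemma \ref{lem:gevrey}(d). For $m=N^3$, that lemma gives
\[
|\mathcal L^mu|\leqslant(N^3+1)\,e^{3N}N^{-2N^3}.
\]
By Cauchy's estimates on disks of radius $1/K$, we also have $|M_bg|\leqslant e^{K^2}\widetilde r^{\,k}$ for $|z|\leqslant r+5/K$. Summing over the at most $50d^2K^2$ forms, we obtain
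\[
\Bigl|\int\widetilde\varphi\,h\,\overline z^k\,dV\Bigr|\leqslant e^{-N^3}\widetilde r^{\,k}.
\]
Hence $(\widetilde\varphi,\widetilde\Nn)$ is $(N,\widetilde r)$-admissible.
\end{proof}

Let $H^2$ be the Hardy space of $\Delta_1\subset\C^n$, in which the monomials form an orthonormal basis. Let $\Pp_K^n\subset H^2$ consist of the polynomials of degree less than $K$ in each variable.

\begin{proposition}\label{prop:sparse}
Let $n\geqslant2$. There is a real function $\varphi\in C_c^\infty(\C^n)$, supported in $\overline\Delta_{3/4}$, such that
\begin{equation}\label{eq:phi}
|\partial^\alpha\db^{\,\beta}\varphi|\leqslant(l+2)^{C(l+1)},\qquad l=|\alpha|+|\beta|,
\end{equation}
and such that the operator $\Bb$ on $H^2$ defined by $\ip{\Bb h}{g}=\int\varphi\,h\,\overline g\,dV$ is compact and self-adjoint, has norm one and infinite rank, and satisfies
\begin{equation}\label{eq:rank}
\dim\Bb(\Pp_K^n)\leqslant CK^{n-\frac12},\qquad K\geqslant1 .
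\end{equation}
\end{proposition}

\begin{proof}
Fix a real bump function $\varphi_0$ on $\C$, of Gevrey order two, with integral $1$ and support in $\{|z|\leqslant\frac12\}$. If $K_0$ is a large integer, then $(\varphi_0,\{0\})$ is $(K_0,\frac12)$-admissible. Put $K_{m+1}=K_m^\Gamma$. As $6\sum_m1/K_m\leqslant\frac14$, we can iterate Lemma \ref{lem:step} to obtain pairs $(\varphi_m,\Nn_m)$ with $\Nn_m\subset\Pp_{K_m}$. Note that
\[
e^{-K}K^{20\Gamma l}\leqslant2^{20\Gamma l}(20\Gamma l)!\,e^{-K/2}.
\]
By part (a) of the lemma, $\varphi_m$ therefore converges in $C^\infty$ to a function $\varphi_\infty$ that satisfies \eqref{eq:phi} and has positive integral. By parts (b) and (c), $\varphi_\infty$ annihilates every $\Nn_m$.

Let $\rho(K)$ be the codimension of the largest subspace of $\Pp_K$ annihilated by $\varphi_\infty$. Then $\rho(K)\leqslant K$ for all $K$, and $\rho(K)\leqslant K_m^{66}$ for $K\leqslant K_{m+1}$. Thus
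\[
\rho(K)\leqslant\sqrt K\qquad\text{if}\quad132^{2m+1}\leqslant\frac{\log K}{\log K_0}\leqslant132^{2m+2}\quad\text{for some }m\geqslant0 .
\]
Repeat the construction with $K_0^{132}$ in place of $K_0$, obtaining $\varphi_\infty^\sharp$ and $\rho^\sharp$. Then $\rho^\sharp(K)\leqslant\sqrt K$ if $\log K/\log K_0$ lies between $132^{2m+2}$ and $132^{2m+3}$. Consequently, $\rho(K)\rho^\sharp(K)\leqslant K^{3/2}$ for \emph{every} $K\geqslant K_0^{132}$. Set
\[
\varphi(z)=\varphi_\infty(z_1)\,\varphi_\infty^\sharp(z_2)\,\varphi_0(z_3)\cdots\varphi_0(z_n).
\]
The operator $\Bb$ is the tensor product of the corresponding one-variable operators, so \eqref{eq:rank} holds. It has infinite rank by Luecking's theorem. It is compact and self-adjoint because $\varphi$ is real and compactly supported in $\Delta_1$. Finally, we multiply $\varphi$ by a constant to get $\|\Bb\|=1$.
\end{proof}

From now on, $\varphi$ and $\Bb$ are fixed, and
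\[
\kappa=\frac{2}{2n-1}>\frac1n .
\]

\begin{lemma}\label{lem:basis}
The space $\mathcal Y=(\ker\Bb)^\perp$ has an orthonormal basis $\{y_j\}_{j\geqslant1}$ with
\[
\sup_{\Delta_{7/8}}|y_j|\leqslant Ce^{-cj^\kappa}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal Y_0=\mathcal Y$ and $\mathcal Y_K=\mathcal Y\cap(\Pp_K^n)^\perp$. These spaces decrease to $\{0\}$. The space $\mathcal Y\ominus\mathcal Y_K$ is the orthogonal projection of $\Pp_K^n$ to $\mathcal Y$, so its dimension equals $\dim\Bb(\Pp_K^n)$. List orthonormal bases of the spaces $\mathcal Y_K\ominus\mathcal Y_{K+1}$ in succession. By \eqref{eq:rank}, $y_j\in\mathcal Y_K$ whenever $j>CK^{n-1/2}$. For such $j$ and $z\in\Delta_{7/8}$,
\[
|y_j(z)|^2\leqslant\sum_{|\alpha|\geqslant K}(7/8)^{2|\alpha|}\leqslant C(7/8)^K .
\]
Choosing $K$ as large as possible proves the lemma.
\end{proof}

Let $Y:\ell^2\to H^2$ be the isometry that sends the $j$-th standard basis vector $\delta_j$ to $y_j$, and define
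\begin{equation}\label{eq:B}
B=Y^*\Bb Y,\qquad\text{so that}\qquad\Bb=YBY^* .
\end{equation}
The operator $B$ is injective, compact and self-adjoint. It has norm one and depends only on $n$.

\section{Localization and differential operators of infinite order}\label{sec:diff}

In this section, we place infinitely many copies of $B$ in $L_a^2(\Omega)$. Translations and dilations induce unitary maps between Bergman spaces that carry Toeplitz operators to Toeplitz operators. We may therefore assume that $\overline\Delta_7\subset U$.

The vectors representing the functionals $h\mapsto\partial^\alpha h(0)$ on $L_a^2(\Omega)$ are linearly independent, since the space contains the polynomials. Their span is dense, since $\Omega$ is connected. List them in order of nondecreasing $|\alpha|$, and let $\{e_\nu\}_{\nu\geqslant1}$ be the orthonormal basis produced by the Gram--Schmidt process. A bounded operator $X$ on $L_a^2(\Omega)$ is called \emph{triangular} if $Xe_\nu\in\operatorname{span}\{e_1,\dots,e_\nu\}$ for all $\nu$.

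Put $m_\nu=\lceil n\nu^{1/n}\rceil$. At least $\nu$ multi-indices satisfy $|\alpha|<m_\nu$. Hence, for $x\in\operatorname{span}\{e_1,\dots,e_\nu\}$ and $g\in L_a^2(\Omega)$, Cauchy's estimates and the boundedness of $\Omega$ give
\begin{equation}\label{eq:local}
|\ip gx|=|\ip{J_0^{m_\nu}g}{x}|\leqslant C_1^{m_\nu}\|x\|\sup_{\Delta_1}|g|,
\end{equation}
where $C_1$ depends only on $\Omega$.

Enumerate the pairs $(a,j)$ of positive integers in order of nondecreasing $a^2j$. The position $\nu(a,j)$ of a pair satisfies
\begin{equation}\label{eq:nu}
\nu(a,j)\leqslant\sum_{b\geqslant1}\frac{a^2j}{b^2}\leqslant2a^2j .
\end{equation}
We identify $\ell^2\otimes\ell^2$ with $L_a^2(\Omega)$ by $\delta_a\otimes\delta_j=e_{\nu(a,j)}$, and we write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

\begin{proposition}\label{prop:copies}
For every $\eta>0$, there is a linear map $\mathcal E$ from the triangular operators to the Hilbert--Schmidt operators, with $\|\mathcal E(X)\|_{\HS}\leqslant\eta\|X\|$, that has the following property. If $X$ is triangular and $\widetilde X=X+\mathcal E(X)$, then there is a linear map $\sigma:\mathcal S\to C_c^\infty(U)$ such that $\sigma(A^*)=\overline{\sigma(A)}$ and
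\[
T_{\sigma(A)}=\widetilde X(A\otimes B)\widetilde X^*,\qquad A\in\mathcal S .
\]
\end{proposition}

\begin{proof}
We argue in three steps.

\textbf{Step 1. Replacing functionals by differential operators.}

Let $q_\nu=\lceil\Lambda\nu^{1/n}\rceil$, where $\Lambda$ is chosen below. For triangular $X$, define
\[
D_\nu h(z)=\ip{J_z^{q_\nu}h}{Xe_\nu},\qquad
R_\nu h(z)=D_\nu h(z)-\ip h{Xe_\nu}.
\]
Then $D_\nu$ has the form \eqref{eq:D}. By \eqref{eq:taylor} and \eqref{eq:local},
\[
\sup_{\Delta_1}|R_\nu h|\leqslant2^{1-q_\nu}C_1^{m_\nu}\|X\|\sup_{\Delta_5}|h| .
\]
The function $\sum_\mu|e_\mu|^2$ is the Bergman kernel on the diagonal, so it is bounded on $\Delta_6$. By the mean value inequality, $C_2^2=\sum_\mu\sup_{\Delta_5}|e_\mu|^2$ is finite. Therefore, for every $j$, the operator $h\mapsto y_jR_\nu h$ from $L_a^2(\Omega)$ to $H^2$ has Hilbert--Schmidt norm at most $2^{1-q_\nu}C_1^{m_\nu}C_2\|X\|$. Fix $\Lambda$, independently of $X$, so large that
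\[
\sum_\nu2^{1-q_\nu}C_1^{m_\nu}C_2\leqslant\eta .
\]

\textbf{Step 2. Defining the perturbation.}

For $a\geqslant1$, let $I_a:\ell^2\to L_a^2(\Omega)$ be the isometry $I_ax=\delta_a\otimes x$, and put
\[
S_ah=\sum_{j\geqslant1}y_jR_{\nu(a,j)}h,\qquad
U_ah=\sum_{j\geqslant1}y_jD_{\nu(a,j)}h=YI_a^*X^*h+S_ah .
\]
By Step 1, both series converge in $H^2$, and $\sum_a\|S_a\|_{\HS}\leqslant\eta\|X\|$. Define
\[
\mathcal E(X)=\sum_aS_a^*YI_a^* .
\]
This map is linear in $X$ and obeys the required bound. Moreover, $\widetilde XI_a=U_a^*Y$. Since $A\otimes B=\sum_{a,b}A_{ab}I_aBI_b^*$, it follows from \eqref{eq:B} that
\begin{equation}\label{eq:sum}
\widetilde X(A\otimes B)\widetilde X^*=\sum_{a,b}A_{ab}\,U_a^*\Bb U_b .
\end{equation}

\textbf{Step 3. Constructing the symbols.}

Consider the series
\begin{equation}\label{eq:fab}
f_{ab}=\sum_{j,k\geqslant1}D_{\nu(b,j)}^t\,\overline D_{\nu(a,k)}^{\,t}\bigl(\varphi\,y_j\,\overline{y_k}\bigr),
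\end{equation}
whose terms are supported in $\overline\Delta_{3/4}$. By \eqref{eq:local}, the at most $q_\nu^n$ coefficients of $D_\nu$ are bounded on $\Delta_1$ by $2^{q_\nu}C_1^{m_\nu}\|X\|$. Write $q=q_{\nu(b,j)}$ and $q'=q_{\nu(a,k)}$. We apply the Leibniz rule, using \eqref{eq:phi} for $\varphi$, and Cauchy's estimates and Lemma \ref{lem:basis} for the other factors. This bounds the $C^l$ norm of the $(j,k)$ term by
\[
C(l)\exp\bigl(Cq\log(2q)-cj^\kappa\bigr)\exp\bigl(Cq'\log(2q')-ck^\kappa\bigr),
\]
with constants independent of $a,b,j,k$.

The quantity $2\gamma\kappa/(\kappa-\gamma)$ equals $4$ at $\gamma=1/n$. So we can fix $\gamma\in(1/n,\kappa)$ for which it is at most $9/2$. By \eqref{eq:nu} and Young's inequality,
\[
Cq\log(2q)\leqslant C'b^{2\gamma}j^\gamma\leqslant\frac c2\,j^\kappa+C''b^{9/2},
\]
and likewise for $q'$. Hence \eqref{eq:fab} converges in $C^\infty$, and
\[
\|f_{ab}\|_{C^l}\leqslant C(l)\exp\bigl(Ca^{9/2}+Cb^{9/2}\bigr).
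\]
Clearly $\overline{f_{ab}}=f_{ba}$. Applying \eqref{eq:parts} to the partial sums and passing to the limit gives
\[
\ip{T_{f_{ab}}h}{g}=\int\varphi\,U_bh\,\overline{U_ag}\,dV=\ip{\Bb U_bh}{U_ag}.
\]
Thus $T_{f_{ab}}=U_a^*\Bb U_b$. For $A\in\mathcal S$, the series $\sigma(A)=\sum_{a,b}A_{ab}f_{ab}$ converges in $C^\infty$. By \eqref{eq:sum}, it has the stated properties.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to remove the perturbation in Proposition \ref{prop:copies}. We keep the notation and the identification of Section \ref{sec:diff}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B$ be given by \eqref{eq:B}. The proof takes three steps.

\textbf{Step 1. Reducing to a triangular operator.}

The Gram--Schmidt process, applied to $Ze_1,Ze_2,\dots$, gives $Z=QZ_0$ with $Q$ unitary and $Z_0$ triangular and invertible. Apply Proposition \ref{prop:copies} with $\eta=(50\|Z_0\|\,\|Z_0^{-1}\|)^{-1}$. Let $\mathcal V$ be the complete metric space of triangular operators $V$ with $\|V\|_{\HS}\leqslant\frac1{10}$. For $V\in\mathcal V$, the operator $X=(I+V)Z_0$ is triangular, and
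\begin{equation}\label{eq:Xt}
\widetilde X=\bigl(I+V+F(V)\bigr)Z_0,\qquad\text{where}\quad F(V)=\mathcal E\bigl((I+V)Z_0\bigr)Z_0^{-1}.
\end{equation}
In the Hilbert--Schmidt norm, $F$ is bounded on $\mathcal V$ by $\frac1{40}$ and has Lipschitz constant at most $\frac1{50}$. In particular, $\|V+F(V)\|_{\HS}\leqslant\frac18$.

\textbf{Step 2. Making the first factor unitary.}

The operator $I+V+F(V)$ is an isometry precisely when $V+V^*+H(V)=0$, where
\[
H(V)=F(V)+F(V)^*+\bigl(V+F(V)\bigr)^*\bigl(V+F(V)\bigr).
\]
The operator $H(V)$ is self-adjoint, and $\|H(V)\|_{\HS}\leqslant\frac1{20}+\frac1{64}<\frac1{10}$. The Lipschitz constant of $H$ on $\mathcal V$ is at most $\frac2{50}+2\cdot\frac18\cdot\frac{51}{50}<\frac12$.

For a self-adjoint Hilbert--Schmidt operator $H$, let $H_+$ be its strictly upper triangular part plus half of its diagonal, with respect to $\{e_\nu\}$. Then $H_++H_+^*=H$ and $\|H_+\|_{\HS}\leqslant\|H\|_{\HS}$. So $V\mapsto-H(V)_+$ is a contraction of $\mathcal V$ into itself. At its fixed point, $W_0=I+V+F(V)$ is an isometry. Since $\|W_0-I\|\leqslant\frac18$, it is invertible, and hence unitary.

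\textbf{Step 3. Identifying the Toeplitz operators.}

Put $W=W_0Q^*$. By \eqref{eq:Xt}, $\widetilde X=W_0Z_0=WZ$. The map $\sigma$ of Proposition \ref{prop:copies} therefore satisfies $T_{\sigma(A)}=WZ(A\otimes B)Z^*W^*$ for all $A\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) After adding a zero summand, we may assume that the Hilbert space is infinite-dimensional. Form a sequence of vectors in groups of $2k+1$. The $j$-th group consists of the $j$-th left and right singular vectors of each $R_i$, taken to be zero if $s_j(R_i)=0$, and the $j$-th vector of a fixed orthonormal basis. Orthonormalize this sequence, discarding dependent vectors, to get a basis $\{x_b\}$. If $b>(2k+1)j$, then $x_b$ is orthogonal to the first $j$ groups, so
\[
\|R_ix_b\|\leqslant s_{j+1}(R_i),\qquad\|R_i^*x_b\|\leqslant s_{j+1}(R_i).
\]
The matrix $A_i$ of $R_i$ in this basis thus has entries $O(e^{-c\max(a,b)^6})$ and belongs to $\mathcal S$. Take $Z=I$ and $f_i=\sigma(A_i)$. Since $B=B^*$, every homogeneous $p$ of degree $m$ satisfies
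\[
p(T_{f_1},\dots,T_{f_k}^*)=W\bigl(p(A_1,\dots,A_k^*)\otimes B^m\bigr)W^* .
\]
As $\|B^m\|=1$, this proves (a).

(b) For the first assertion, apply (a) to the nilpotent Jordan block of size $m$. For the second, take $Z=I$, and consider the finite matrices whose nonzero entries lie in the first row and off the diagonal. Any two of them have product zero, and $\sigma$ is injective.

(c) Let $\Pi$ be the orthogonal projection onto the span of an eigenvector of $B$ with eigenvalue $\pm1$, so that $B\Pi B=\Pi$. For $A\in M_k(\C)$, regard
\[
\widehat A=\begin{pmatrix}0&A\\0&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&I\\I&0\end{pmatrix}
\]
as elements of $\mathcal S$. Then $\widehat A\,\widehat{A'}=0$ and $\widehat AJ\widehat{A'}=\widehat{AA'}$. Apply Theorem \ref{thm:main} with the positive invertible operator $Z=(I+\frac12J\otimes\Pi)^{1/2}$. We have
\[
(\widehat A\otimes B)Z^2(\widehat{A'}\otimes B)
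=(\widehat A\otimes\Pi)Z^2(\widehat{A'}\otimes\Pi)
=\tfrac12\,\widehat{AA'}\otimes\Pi .
\]
Hence $\omega(A)=2\sigma(\widehat A)$ and $\pi(A)=2WZ(\widehat A\otimes\Pi)ZW^*$ have the required properties.
\end{proof}

\end{document}
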